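\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\gap}{gap}

\title{Deterministic Envy-Free Chore Division\\ with Polynomially Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the division of a divisible chore among $n$ agents whose additive costs can be accessed only through Robertson--Webb queries.
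The whole chore must be allocated, and no agent may envy another.
For a cake, a deterministic protocol with polynomially many queries was found very recently.
For a chore, the best deterministic bound is $2^{n\log_2 n+O(n)}$, and the best randomized bound is $O(n^{12}\log n)$ in expectation.
We improve on both by giving a deterministic protocol that uses $O(n^7\log n)$ queries in the worst case, for arbitrary nonatomic costs.
Thus the deterministic query complexity of envy-free chore division is polynomial.
Part of the protocol resembles an approach of Zhou and Wu for indivisible chores, in which small items are spread evenly and large items are used to protect agents from envy.
We combine this part with a procedure that trims $n$ given bundles until they are exactly envy-free.
\end{abstract}

\section{Introduction}

Dividing a resource among people with different preferences is a classical problem of mathematics, economics and computer science.
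When the resource is divisible, it is modeled by the interval $[0,1]$, on which each of $n$ agents has her own measure.
It is called a \emph{cake} if the measures are values and a \emph{chore} if they are costs, as with the hours of a night shift.
An allocation is \emph{envy-free} (EF) if every agent finds her own bundle at least as desirable as any other.
Such allocations exist in both settings~\cite{Su99}.
The difficulty lies in finding one when the measures are private and are revealed only by the evaluation and cut queries of Robertson and Webb~\cite{RW98}.

For a cake, this question is now largely understood.
Brams and Taylor~\cite{BT95} gave a finite protocol for every $n$, and Aziz and Mackenzie~\cite{AM16} gave the first one whose number of queries is bounded in terms of $n$.
Their bound, a tower of exponentials, was lowered to $n^{O(n^2)}$ by Sokolov~\cite{Sok23} and to $n^{O(1)}2^n$ by Ye and Bai~\cite{YB26}.
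Mackenzie and Suzuki~\cite{MS26} then found a randomized protocol with polynomially many expected queries, and Aziz~\cite{Aziz26} found a deterministic one with $O(n^7\log n)$ queries.

Progress on chores has been slower.
The problem was posed by Gardner~\cite{Gar78}.
Peterson and Su~\cite{PS09} gave a finite protocol for every $n$, and Dehghani et al.~\cite{DFHY18} gave a bounded one.
To our knowledge, the best bounds are those of Farhadi and Hajiaghayi~\cite{FH26}.
Their deterministic protocol uses $2^{n\log_2 n+O(n)}$ queries, and their Las Vegas protocol uses $O(n^{12}\log n)$ queries in expectation.
This leaves open whether polynomially many queries suffice without randomness.

\subsection{Main Results}

We show that they do.
Our worst-case bound is also smaller than the known expected bound.

\smallskip\noindent
{\bf Result 1} (Theorem~\ref{thm:main}){\bf.}
{\em For $n$ agents with arbitrary nonatomic additive costs, a complete and exactly envy-free allocation of a chore can be found deterministically with $O(n^7\log n)$ queries.}

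\smallskip\noindent
{\bf Result 2} (Corollary~\ref{cor:perfect}){\bf.}
{\em With $O(n^4\log(1/\epsilon))$ more queries, we can also ensure that every bundle costs every agent a fraction $1/n\pm\epsilon$ of her total cost.}

\smallskip
As is usual in this model, only queries are counted.
The computation between queries is finite, but one subroutine takes exponential time.

\paragraph{Main Challenge}
Bounded protocols typically let one agent cut the unallocated part, called the \emph{residue}, into $n$ equal pieces, and then trim the pieces until there is no envy.
Trimming a piece of a chore makes it attractive to other agents, which forces further trims.
Resolving these interactions recursively takes exponentially many queries.
Moreover, an envy-free trimming need not make much progress.
If one piece is nearly free for everyone except the cutter, then almost all of their cost may return to the residue.
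We must therefore find the trims with few queries and also control how deep they go.

\paragraph{Our Techniques}
Part of our protocol resembles the work of Zhou and Wu~\cite{ZW24} on indivisible chores and approximate envy-freeness up to any item (EFX).
They combine two principles.
Items that are small for everybody can be grouped into bundles that all agents regard as comparable.
An item that is large for agent $i$, once it is placed in another bundle, shields $i$ from that bundle, however the small items are later allocated.

For a divisible chore similar principles can be applied repeatedly, with size measured against the current residue, and they then lead to exact envy-freeness.
Each trimming of the residue yields a piece that is large for the cutter, in the sense that its excess over her own piece is comparable to the new residue.
We pass pieces along cycles of agents until a large piece lies in a bundle where it gives a new shield.
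This creates a little envy.
To remove it, we cut the residue into small items and attach to every bundle a stack of blocks that look even to all agents.
We then trim again, and evenness forces the trims to stay inside the stacks.
After at most $n^2$ new shields, the whole chore is allocated.

To find the trims, we guess the graph of ties between agents and trimmed pieces.
There are $2^{O(n\log n)}$ candidate graphs.
Any two can be compared by a chain of $O(n)$ monotonicity inferences, and queries at suitable quantiles advance most of these comparisons at once.
In this way $O(n^4)$ queries either find a solution or refute half of the candidates.

\subsection{Other Related Works}

Several ingredients come from the cake-cutting literature.
In the divisible setting, a shield is the irrevocable advantage of Brams and Taylor~\cite{BT95}, also called domination.
Exchanging pieces to create new dominations is due to Aziz and Mackenzie~\cite{AM16}.
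Ye and Bai~\cite{YB26} show that polynomially many exchanges suffice, using strongly connected graphs and a separation between tiny and huge margins; Section~\ref{sec:complete} is a variant of that scheme.
Setting part of a chore aside in order to add it later is the reserve technique of~\cite{PS09,DFHY18}.
The protocol of Aziz~\cite{Aziz26} also rests on a polynomial-query trimming subroutine, called certified trimming.
Section~\ref{sec:trim} plays the corresponding role here.
We prove it from scratch, but claim no priority for efficient trimming as such.

Trimming is a matching market with nonlinear utilities.
The existence of equilibria in such markets is classical~\cite{Gale84,ADG91}, and Alaei et al.~\cite{AJM16} characterize them recursively.
Our use of $n$ agents with $n+1$ options comes from rent division with a secretive agent~\cite{FHM19}, and our elimination of candidates follows the halving paradigm of learning theory~\cite{Lit88}.
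The even partition of Lemma~\ref{lem:even} uses a known rounding method; see Alon and Graur~\cite{AG21}.

On the negative side, $\Omega(n^2)$ lower bounds for envy-free division appear in~\cite{Pro09,FH26}.
When values can have both signs, no bound in terms of $n$ exists, even in expectation~\cite{FH26}.

\subsection{Paper Outline}

Section~\ref{sec:prelim} sets up the model.
Section~\ref{sec:trim} gives the trimming procedure, and Section~\ref{sec:repair} combines it with even partitions to remove small envy.
Section~\ref{sec:complete} presents the complete protocol.
Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Let $N=[n]=\{1,\ldots,n\}$, where $n\ge2$.
Each agent $i$ has a nonatomic probability measure $c_i$ on $[0,1]$.
Intervals of cost zero are allowed.
A \emph{piece} is a finite union of intervals, and we disregard endpoints throughout.
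An evaluation query returns $c_i([a,b])$.
A cut query, given $a$ and $0\le t\le c_i([a,1])$, returns some $b$ with $c_i([a,b])=t$.

\begin{definition}[EF]
An allocation $\bX=(X_1,\ldots,X_n)$ is a tuple of disjoint pieces, called bundles.
The gap of agent $i$ at bundle $k$ is
\[
\gap_i(\bX,k)=c_i(X_k)-\min_{l}c_i(X_l).
\]
Bundle $k$ is a favorite of $i$ if this gap is zero.
The allocation is envy-free (EF) if bundle $i$ is a favorite of agent $i$ for all $i$.
It is complete if the bundles cover $[0,1]$.
\end{definition}

The protocol keeps a finite set of \emph{marks}, initially $\{0,1\}$.
The intervals between consecutive marks are called \emph{items}.
When a mark is added, every agent evaluates the new items, at a total cost of $O(n)$ queries.
All pieces that we store are unions of items, so their costs are known.
To \emph{arrange} a piece is to lay its items end to end in a chosen order.
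A \emph{tail} of an arranged piece is a final segment of it.
For any one agent, a single query inside the appropriate item gives the cost of a tail of given length, or finds a tail of given cost.
Such a query does not by itself add a mark.

A \emph{state} $(\bX,R)$ consists of an allocation and a piece $R$ disjoint from it, the residue.
A state $(\bX',R')$ \emph{extends} $(\bX,R)$ if $X_k\subseteq X'_k$ for all $k$, and the pieces $X'_k\setminus X_k$ together with $R'$ partition $R$.

\begin{definition}[Shielded Pair]
In a state $(\bX,R)$, a pair $(i,k)$ of an agent and a bundle is shielded if $\gap_i(\bX,k)\ge c_i(R)$.
\end{definition}

\begin{lemma}\label{lem:persist}
A pair that is shielded in $(\bX,R)$ is shielded in every extension $(\bX',R')$.
\end{lemma}
\begin{proof}
Let $(i,k)$ be shielded and let $l$ be a favorite of $i$ in $\bX$. Then
\[
c_i(X'_k)-c_i(X'_l)\ge c_i(R)-c_i(X'_l\setminus X_l)\ge c_i(R').\qedhere
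\]
\end{proof}

\section{Envy-Free Trimming}\label{sec:trim}

In this section we trim arbitrary bundles until they can be assigned without envy.
Property~(b) below is a minimality condition, which will later bound the depth of the trims.

\begin{theorem}\label{thm:trim}
Given disjoint arranged pieces $Z_1,\ldots,Z_n$, we can find with $O(n^5\log n)$ queries tails $T_k\subseteq Z_k$ such that the bundles $Y_k=Z_k\setminus T_k$ have the following properties.
\begin{itemize}
\item[(a)] The agents can be matched to distinct favorite bundles.
\item[(b)] For every nonempty $J\subseteq N$, the set of bundles that are favorites of some agent in $J$ has more than $|J|$ members, or contains a bundle $k$ with $T_k=\emptyset$.
\end{itemize}
In particular, taking $J=N$, some piece is not trimmed.
\end{theorem}

We first solve an abstract problem.
A \emph{market} consists of increasing bijections $f_{ik}:\mathbb{R}\to\mathbb{R}$ for $i,k\in[n]$.
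Here $f_{ik}(p_k)$ is the cost to agent $i$ of \emph{slot} $k$ at \emph{price} $p_k$.
A query evaluates some $f_{ik}$ or $f_{ik}^{-1}$, and so \emph{records} one point on the graph of $f_{ik}$.
Given prices $p_1,\ldots,p_n$, the favorites of $i$ are the slots $k\in[n]$ that minimize $f_{ik}(p_k)$.
The prices are \emph{valid} if they are all at most $0$ and satisfy (a) and (b), with $p_k=0$ in place of $T_k=\emptyset$.

\begin{lemma}\label{lem:market}
A deterministic algorithm finds valid prices in any market, and records all the values $f_{ik}(p_k)$, with $O(n^5\log n)$ queries.
\end{lemma}

\subsection{Candidate Graphs}

Let $m_i=\min_{k\in[n]}f_{ik}(0)$.
We add a slot $0$ with fixed price $p_0=0$ and costs $f_{i0}(0)=m_i$.

\begin{definition}[Candidate, Solution]
A candidate is a bipartite graph $H$ between the $n$ agents and the $n+1$ slots that has at most $2n$ edges and admits nonnegative edge weights summing to $n+1$ at each agent and to $n$ at each slot.
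An $H$-solution is a vector $(p,u)$, with $p_0=0$, such that $u_i\le f_{ik}(p_k)$ for all $i\in[n]$ and $0\le k\le n$, with equality on the edges of $H$.
\end{definition}

There are at most $(n^2+n+1)^{2n}=2^{O(n\log n)}$ candidates.

\begin{lemma}\label{lem:exist}
Every market has an $H$-solution for some candidate $H$.
The prices of any such solution are valid.
\end{lemma}
\begin{proof}
Choose $C>0$ with $f_{ik}(-C)<m_i$ for all $i,k\in[n]$.
Consider the pairs $(p,z)$ in which $p\in[-C,1]^n$ and $z$ is a nonnegative $n\times(n+1)$ matrix with all row sums $n+1$.
Let $d_k=\sum_i z_{ik}$.
Map $(p,z)$ to the set of pairs $(p',z')$ such that $p'$ maximizes $\sum_{k\ge1}p'_k(d_k-n)$, and each row $i$ of $z'$ is supported on the slots attaining $u_i:=\min_{0\le k\le n}f_{ik}(p_k)$.
This correspondence has nonempty convex values and a closed graph.
By Kakutani's theorem it has a fixed point $(p,z)$.

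If $d_k>n$ for some $k\ge1$, then $p_k=1$.
Hence $f_{ik}(p_k)>m_i$ for all $i$, and so $d_k=0$, a contradiction.
Thus $d_k\le n$ for all $k\ge1$, which gives $d_0\ge n$.
Some agent therefore has $u_i=m_i$, so no price equals $-C$.
This forces $d_k\ge n$ for all $k\ge1$.
It follows that all $n+1$ column sums equal $n$.
Now consider the polytope of nonnegative matrices with these row and column sums whose support lies in that of $z$.
Its equations have rank at most $2n$, so a vertex has at most $2n$ positive entries.
The support of a vertex is a candidate $H$, and $(p,u)$ is an $H$-solution.

Next let $(p,u)$ be any $H$-solution.
By counting weights, a nonempty set $J$ of agents has at least $\frac{n+1}{n}|J|$ neighbors in $H$, and hence at least $|J|+1$.
Every neighbor of agent $i$ other than slot $0$ is a favorite of $i$.
Hall's theorem gives a perfect matching of $H$ between the agents and the slots $1,\ldots,n$, which proves~(a).
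If $i$ is matched to $k$, then $f_{ik}(p_k)=u_i\le m_i\le f_{ik}(0)$, so $p_k\le0$.

Property~(b) is immediate if slot $0$ is not a neighbor of $J$.
Otherwise some $i\in J$ has $u_i=m_i=f_{ik}(0)$ for some $k\ge1$.
Then $u_i\le f_{ik}(p_k)\le f_{ik}(0)=u_i$, so $k$ is a favorite of $i$ and $p_k=0$.
\end{proof}

\subsection{Refuting Half of the Candidates}

We begin by querying all the values $f_{ik}(0)$, so that the numbers $m_i$ are known.
At any later time, a market is \emph{consistent} if it agrees with all recorded points.
Let $W(H)$ be the set of vectors that are $H$-solutions in at least one consistent market.
The candidate $H$ is \emph{alive} if $W(H)\ne\emptyset$.
The sets $W(H)$ only shrink over time, and by Lemma~\ref{lem:exist} some candidate is always alive.

A \emph{node} is an agent or one of the slots $1,\ldots,n$, so there are $2n$ nodes.
Each node $v$ indexes one coordinate of $(p,u)$.
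For an alive candidate $H$, let $L_v(H)$ and $U_v(H)$ be the infimum and supremum of this coordinate over $W(H)$.
They may be infinite.
Membership in $W(H)$ depends only on how each coordinate compares with the finitely many numbers recorded at its node.
Hence $W(H)$ is a finite union of boxes, and it can be computed by enumeration without any query.

\paragraph{The Algorithm}
The algorithm works in rounds (see Algorithm~\ref{alg:quantile}).
Let $\cA$ be the set of candidates alive at the start of a round, and let $q=32n$.
For each node $v$, sort the finite values $U_v(H)$, $H\in\cA$, with multiplicity.
If there are $M$ of them, let $Q_v$ consist of those of rank $\lceil tM/q\rceil$ for $t\in[q]$, with $Q_v=\emptyset$ if $M=0$.
Then
\begin{equation}\label{eq:quantile}
\text{each component of $\mathbb{R}\setminus Q_v$ contains $U_v(H)$ for at most $|\cA|/q$ candidates $H\in\cA$.}
\end{equation}
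We query every function incident to $v$ at every point of $Q_v$.
A round takes at most $2n\cdot q\cdot n=64n^3$ queries.

\begin{algorithm}[htb]
\caption{Quantile Search}\label{alg:quantile}
query $f_{ik}(0)$ for all $i,k\in[n]$\;
\Repeat{some $W(H)$ contains a vector $(p,u)$ for which all values $f_{ik}(p_k)$ are recorded}{
 compute the alive candidates and the sets $Q_v$\;
 for every slot $v=k\ge1$, query $f_{ik}(s)$ for all $s\in Q_v$ and $i\in[n]$\;
 for every agent $v=i$, query $f_{ik}^{-1}(s)$ for all $s\in Q_v$ and $k\in[n]$\;
}
\KwOut{$(p_1,\ldots,p_n)$}
\end{algorithm}

If the algorithm stops, then $(p,u)$ is an $H$-solution in the true market, so the output is valid.
To bound the number of rounds, we follow pairs $(H,H')$ of alive candidates, allowing $H=H'$.
We say that $H$ is \emph{below} $H'$ at node $v$ if $U_v(H)\le L_v(H')$.
In that case both numbers are finite.
The \emph{score} of the pair is the number of nodes at which $H$ is below $H'$, plus the number at which $H'$ is below $H$.
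It lies between $0$ and $4n$, and it never decreases while both candidates are alive.

A round \emph{misses} the pair $(H,H')$ if, at its start, there is a node $v$ at which $H$ is below $H'$ and $[U_v(H),L_v(H')]\cap Q_v=\emptyset$, or if the same holds with $H$ and $H'$ exchanged.

\begin{claim}\label{cl:miss}
A round misses at most $|\cA|^2/8$ pairs.
\end{claim}
\begin{proof}
Fix $v$ and $H'$.
If $[U_v(H),L_v(H')]$ is nonempty and avoids $Q_v$, then $U_v(H)$ lies in the component of $\mathbb{R}\setminus Q_v$ that contains $L_v(H')$.
By~\eqref{eq:quantile}, this happens for at most $|\cA|/q$ candidates $H$.
Summing over $H'$, the $2n$ nodes and the two directions gives $4n|\cA|^2/q=|\cA|^2/8$.
\end{proof}

\begin{claim}\label{cl:advance}
Suppose that a round does not miss $(H,H')$ and that both candidates are alive after it.
Then the score of the pair increases in this round, or the algorithm stops.
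\end{claim}
\begin{proof}
Let $J$ be the set of agents at which $H$ is below $H'$ at the start of the round.
Let $K$ be the set of such slots, together with slot $0$.
After the round, take any $(p,u)\in W(H)$ and $(p',u')\in W(H')$, witnessed by consistent markets $f$ and $f'$ respectively.
We make two inferences.
\begin{itemize}
\item Let $i\in J$, and let $ik$ be an edge of $H$ with $k\ge1$.
The pair is not missed, so some quantile $s$ at agent $i$ satisfies $u_i\le s\le u'_i$.
The round has recorded a number $t$ with $f_{ik}(t)=f'_{ik}(t)=s$.
Since
\[
f_{ik}(p_k)=u_i\le s\le u'_i\le f'_{ik}(p'_k),
\]
we obtain $p_k\le t\le p'_k$.
\item Let $k\in K$, and let $ik$ be an edge of $H'$.
There is a number $s$ with $p_k\le s\le p'_k$ for which $t=f_{ik}(s)=f'_{ik}(s)$ is known.
(For $k=0$, take $s=0$ and $t=m_i$.) Then
\[
u_i\le f_{ik}(p_k)\le t\le f'_{ik}(p'_k)=u'_i.
\]
\end{itemize}
In both cases $s$ and $t$ do not depend on the two chosen vectors.
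So after the round, $H$ is below $H'$ at every node that is an $H$-neighbor of $J$ or an $H'$-neighbor of $K$.

Suppose that the score does not increase.
Then all $H$-neighbors of $J$ lie in $K$, and all $H'$-neighbors of $K$ lie in $J$.
Counting the weights of $H$ and then of $H'$ gives
\[
(n+1)|J|\le n|K|\le(n+1)|J|.
\]
Since $K\ne\emptyset$ and $n$ is coprime to $n+1$, we have $|K|=n+1$ and $|J|=n$.
Thus $H$ was below $H'$ at every node.
By symmetry, $H'$ was also below $H$ at every node.
At the start of the round we therefore had, for every $v$,
\[
U_v(H)\le L_v(H')\le U_v(H')\le L_v(H)\le U_v(H).
\]
Hence $W(H)$ was a single vector.
As the pair was not missed, the coordinate of this vector at each node $v$ belongs to $Q_v$.
The round has thus recorded all its values $f_{ik}(p_k)$.
The vector is still in $W(H)$ because $H$ is alive, so the algorithm stops.
\end{proof}

\begin{proofof}{Lemma~\ref{lem:market}}
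Consider $8n$ consecutive rounds in which the algorithm does not stop.
Let $\cA$ and $\cA'$ be the sets of candidates alive before and after them.
By Claim~\ref{cl:advance}, each pair in $\cA'\times\cA'$ is missed in at least $4n$ of these rounds.
By Claim~\ref{cl:miss},
\[
4n|\cA'|^2\le 8n\cdot|\cA|^2/8,
\]
so $|\cA'|\le|\cA|/2$.
There are $2^{O(n\log n)}$ candidates and one is always alive.
Hence the algorithm stops within $O(n^2\log n)$ rounds, each of which takes $O(n^3)$ queries.
\end{proofof}

\subsection{Intervals of Cost Zero}

The cost of a trimmed piece need not be strictly monotone in its length.
We handle this by breaking ties on behalf of the agents.

\begin{lemma}\label{lem:weak}
Let $F_{ik}:\mathbb{R}\to\mathbb{R}$ be nondecreasing and onto for $i,k\in[n]$, and let an inverse query return an arbitrary preimage.
Then valid prices for $F$ can be found with $O(n^5\log n)$ queries.
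\end{lemma}
\begin{proof}
We run Algorithm~\ref{alg:quantile} on a virtual market $f$, whose answers we supply.
For each node $v$ we keep a finite set $S_v\subset\mathbb{R}$ and a nondecreasing labeling $\lambda_v:S_v\to\mathbb{R}$.
Initially $S_v=\{0\}$ and $\lambda_v(0)=0$.
We maintain that the recorded points $(a,b)$ of each $f_{ik}$ form a strictly increasing function and satisfy
\begin{equation}\label{eq:label}
F_{ik}(\lambda_k(a))=\lambda_i(b).
\end{equation}
Here the subscript $k$ refers to the slot and $i$ to the agent.

A query whose answer is already recorded gets that answer.
If the argument of a new query is not in the relevant set $S_v$, we first insert it with the label of a nearest member.
Let $(a^-,b^-)$ and $(a^+,b^+)$ be the nearest recorded points of $f_{ik}$ on the two sides of the argument.
If one of them is absent, its coordinates and their labels are taken to be $-\infty$ or $+\infty$.
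\begin{itemize}
\item For a query $f_{ik}(a)$, we ask for $y=F_{ik}(\lambda_k(a))$.
By monotonicity, $\lambda_i(b^-)\le y\le\lambda_i(b^+)$.
So a new number $b\in(b^-,b^+)$ can be inserted into $S_i$ with label $y$, keeping $\lambda_i$ nondecreasing.
We answer $b$.
\item For a query $f_{ik}^{-1}(b)$, we ask for a preimage of $\lambda_i(b)$ under $F_{ik}$.
Let $z$ be the point of $[\lambda_k(a^-),\lambda_k(a^+)]$ nearest to it.
By monotonicity and~\eqref{eq:label}, $z$ is also a preimage.
In the same way as above, we insert a new number $a\in(a^-,a^+)$ into $S_k$ with label $z$, and answer $a$.
\end{itemize}

At all times the answers agree with some market, obtained by piecewise linear interpolation.
The algorithm therefore stops within the bound of Lemma~\ref{lem:market}, with valid virtual prices $p_k$.
We output the prices $\lambda_k(p_k)$.
They are at most $0$, and they equal $0$ whenever $p_k=0$.
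All values $f_{ik}(p_k)$ are recorded, so by~\eqref{eq:label} every virtual favorite is a favorite under $F$.
Hence (a) and (b) carry over.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:trim}}
Let $\ell_k$ be the length of $Z_k$.
For $p\in[-\ell_k,0]$, let $F_{ik}(p)$ be the cost to agent $i$ of $Z_k$ with its tail of length $|p|$ removed.
This function is continuous because $c_i$ is nonatomic.
Extend it continuously to $\mathbb{R}$ with slope $1$ on both sides.
Each query to $F_{ik}$ takes at most one Robertson--Webb query.

Take valid prices from Lemma~\ref{lem:weak}, and let $T_k$ be the tail of length $\min\{|p_k|,\ell_k\}$.
Marking these tails takes $O(n^2)$ queries.
Since $c_i(Y_k)=\max\{0,F_{ik}(p_k)\}$, every favorite slot is a favorite bundle.
Also $p_k=0$ implies $T_k=\emptyset$.
Thus (a) and (b) hold.
\end{proofof}

\section{Removing Small Envy}\label{sec:repair}

In this section we show that envy which is small compared with the residue can be removed without taking anything out of the existing bundles.
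At the same time, every sufficiently large gap becomes a shield.

\begin{theorem}\label{thm:repair}
Let $0<\eta\le 1/(20n^2)$.
Let $(\bX,R)$ be a state with $c_i(R)>0$ and $\gap_i(\bX,i)\le\eta\, c_i(R)$ for all $i\in N$.
With $O(n^5\log n+n^4\log(1/\eta))$ queries we can find an extension $(\bX',R')$ such that
\begin{itemize}
\item[(i)] $\bX'$ is EF after its bundles are renumbered;
\item[(ii)] every pair $(i,k)$ with $\gap_i(\bX,k)\ge10n^2\eta\, c_i(R)$ is shielded in $(\bX',R')$;
\item[(iii)] $c_i(X'_k\setminus X_k)\ge(1/n-9n\eta)\,c_i(R)$ for all $i,k$.
\end{itemize}
\end{theorem}

\subsection{Even Partitions}

As in~\cite{ZW24}, we use small items to form pieces that look alike to all agents.
Since our items can be cut further, the error can be made exponentially small.

\begin{lemma}\label{lem:even}
Let $P$ be a piece, let $w_1,\ldots,w_r>0$ sum to $1$, and let $0<\delta\le1/2$.
With $O(rn^3\log(r/\delta))$ queries we can partition $P$ into $P_1,\ldots,P_r$ such that $|c_i(P_s)-w_sc_i(P)|\le\delta\, c_i(P)$ for all $i$ and $s$.
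\end{lemma}
\begin{proof}
We first extract a single share $w$.
We maintain disjoint pieces $I,F\subseteq P$ and weights $z_e\in[0,1]$ on the items of $F$ such that
\[
c_i(I)+\sum_{e\subseteq F}z_ec_i(e)=w\,c_i(P)\qquad\text{for all }i\in N.
\]
Initially $I=\emptyset$, $F=P$ and $z_e=w$.
In one step, every agent marks $F$ into $2n$ parts of equal cost to her, which takes $O(n^3)$ queries in total.
New items inherit their weights.
Now each item of $F$ costs each agent $i$ at most $c_i(F)/(2n)$.

Replace $z$ by a vertex of the polytope defined by the $n$ equations above and $0\le z_e\le1$.
At most $n$ of its coordinates are fractional.
Move the items of weight $1$ from $F$ to $I$, and drop those of weight $0$ from $F$.
This at least halves $c_i(F)$ for every $i$.
After $\lceil\log_2(1/\delta')\rceil$ steps we have $|c_i(I)-w\,c_i(P)|\le\delta'c_i(P)$.

For the general case, put $\delta'=\delta/r$.
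For $s=1,\ldots,r-1$, extract $P_s$ as the share $w_s/(w_s+\cdots+w_r)$ of what remains, and let $P_r$ be the rest.
By induction, both $P_s$ and the remainder after it have cost within $s\delta'c_i(P)$ of their targets.
\end{proof}

\subsection{Confining the Trims}

\paragraph{The Algorithm}
We apply Lemma~\ref{lem:even} twice.
First we partition $R$, with error $\eta$, into a reserve $E$ of share $8n^2\eta$ and pieces $D_1,\ldots,D_n$ of share $(1-8n^2\eta)/n$ each.
For all $i,k,l$ we then have
\begin{equation}\label{eq:reserve}
7n^2\eta\, c_i(R)\le c_i(E)\le 9n^2\eta\, c_i(R),\qquad |c_i(D_k)-c_i(D_l)|\le2\eta\, c_i(R).
\end{equation}
Second we partition $E$ into $n^2$ \emph{blocks} $E_{k,h}$, for $k,h\in[n]$, such that for all $i$
\begin{equation}\label{eq:block}
\left|c_i(E_{k,h})-\frac{c_i(E)}{n^2}\right|\le\frac{c_i(E)}{4n^3}.
\end{equation}
Let $Z_k$ consist of $X_k,D_k,E_{k,1},\ldots,E_{k,n}$, arranged in this order.
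We apply Theorem~\ref{thm:trim} to these pieces and output $X'_k=Z_k\setminus T_k$ and $R'=\bigcup_kT_k$.

\begin{claim}\label{cl:confine}
Every tail $T_k$ is contained in $E$.
\end{claim}
\begin{proof}
Say that $k$ \emph{splits level} $h$ if $T_k$ contains some but not all of $E_{k,h}$.
Each $k$ splits at most one level, and an untrimmed piece splits none.
Since some piece is untrimmed, some level $h\in[n]$ is not split at all.
Let $J=\{k:E_{k,h}\subseteq T_k\}$.
For $k\notin J$, the tail $T_k$ lies in the blocks after $E_{k,h}$.
It therefore suffices to show that $J$ is empty.

Take $i\in J$ and $k\notin J$.
The bundle $X'_i$ is contained in the union of $X_i$, $D_i$ and $h-1$ blocks.
The bundle $X'_k$ contains $X_k$, $D_k$ and $h$ blocks.
By the hypothesis on $\gap_i(\bX,i)$, together with~\eqref{eq:reserve} and~\eqref{eq:block},
\[
c_i(X'_k)-c_i(X'_i)\ge-3\eta\, c_i(R)+\left(\frac1{n^2}-\frac{2h-1}{4n^3}\right)c_i(E)
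\ge-3\eta\, c_i(R)+\frac{c_i(E)}{2n^2}>0.
\]
So all favorites of the agents in $J$ are among the $|J|$ bundles indexed by $J$.
All of these bundles are trimmed, since blocks have positive cost.
By Theorem~\ref{thm:trim}(b), $J$ is empty.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:repair}}
Let $\bX^+=(X_k\cup D_k)_{k\in[n]}$.
By Claim~\ref{cl:confine}, $(\bX',R')$ extends $(\bX^+,E)$, which in turn extends $(\bX,R)$.
Property~(i) is Theorem~\ref{thm:trim}(a).
For a pair $(i,k)$ as in~(ii), the bounds~\eqref{eq:reserve} and $n\ge2$ give
\[
\gap_i(\bX^+,k)\ge(10n^2-2)\eta\, c_i(R)\ge 9n^2\eta\, c_i(R)\ge c_i(E).
\]
The pair is thus shielded in $(\bX^+,E)$, and (ii) follows from Lemma~\ref{lem:persist}.
Property~(iii) holds because $D_k\subseteq X'_k\setminus X_k$ and $c_i(D_k)\ge(1/n-8n\eta-\eta)c_i(R)$.

The first partition takes $O(n^4\log(n/\eta))$ queries.
The second partition and the trimming each take $O(n^5\log n)$.
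\end{proofof}

\section{Complete Envy-Free Allocations}\label{sec:complete}

We now prove the main result.

\begin{theorem}\label{thm:main}
There is a deterministic protocol that, for any $n\ge2$ agents with nonatomic additive costs, returns a complete EF allocation of the chore after $O(n^7\log n)$ Robertson--Webb queries.
\end{theorem}

Let $(\bB,R)$ be a state in which $\bB$ is EF.
Its \emph{exposure graph} $G$ has the agents as vertices, and has an arc $i\to k$ whenever $i\ne k$ and the pair $(i,k)$ is not shielded.
We proceed according to whether $G$ is strongly connected.

\subsection{Creating a New Shield}

\begin{lemma}\label{lem:shield}
If $G$ is strongly connected, then with $O(n^5\log n)$ queries we can find an extension of $(\bB,R)$ that has strictly more shielded pairs and is EF after its bundles are renumbered.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:persist}, no extension loses a shield, so it is enough to gain one.

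\emph{Step 1: obtaining a large piece.}
Agent $1$ cuts $R$ into $n$ pieces of equal cost to her.
Arrange them arbitrarily and apply Theorem~\ref{thm:trim}.
Number the trimmed pieces so that $\bY=(Y_1,\ldots,Y_n)$ is EF, and let $T=\bigcup_kT_k$.

Suppose first that $c_i(T)=0$ for some agent $i$.
Then $((B_k\cup Y_k)_{k},T)$ is an EF extension in which all pairs of $i$ are shielded.
Since $i$ had an outgoing arc in $G$, we are done.

Assume from now on that $c_i(T)>0$ for all $i$.
Let $Y_{k^*}$ be an untrimmed piece.
The pieces were equal for agent $1$ before trimming, so
\begin{equation}\label{eq:large}
\gap_1(\bY,k^*)=\max_kc_1(T_k)\ge c_1(T)/n.
\end{equation}
In particular $k^*\ne1$.

\emph{Step 2: moving the pieces.}
Take a simple path $1=a_r\to a_{r-1}\to\cdots\to a_0=k^*$ in $G$, where $1\le r\le n-1$.
We define permutations $\pi_0,\ldots,\pi_r$, where $\pi_t(i)$ is the index of the piece of $\bY$ that agent $i$ holds after $t$ moves.
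Let $\pi_0$ be the identity.
For $t\in[r]$, choose a simple directed cycle of $G$ through the arc $a_t\to a_{t-1}$, which exists by strong connectivity.
Obtain $\pi_t$ from $\pi_{t-1}$ by letting each agent on this cycle take the piece of her successor.
By induction $\pi_t(a_t)=k^*$, and so $\pi_r(1)=k^*$.

For $0\le t\le r$, define
\[
\gamma_t=\max_{i\in N}\frac{\gap_i(\bY,\pi_t(i))}{c_i(T)},\qquad \eta_t=(20n^2)^{t-n}.
\]
We have $\gamma_0=0$, while $\gamma_r\ge1/n>\eta_r$ by~\eqref{eq:large}.
Let $t\ge1$ be the first index with $\gamma_t>\eta_t$, and let $j$ be an agent attaining $\gamma_t$.
Put $\eta=\eta_{t-1}$ and $\pi=\pi_{t-1}$, so that $\gamma_{t-1}\le\eta$.
Agent $j$ must have changed her piece in move $t$.
Hence $G$ has an arc $j\to k$ with $\pi_t(j)=\pi(k)$, and
\begin{equation}\label{eq:jump}
c_j(Y_{\pi(k)})-c_j(Y_{\pi(j)})\ge(20n^2-1)\,\eta\, c_j(T).
\end{equation}

\emph{Step 3: removing the envy.}
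Let $X_i=B_i\cup Y_{\pi(i)}$ for all $i$.
Then $(\bX,T)$ extends $(\bB,R)$.
Since $\bB$ is EF, every agent $i$ has
\[
\gap_i(\bX,i)\le\gap_i(\bY,\pi(i))\le\eta\, c_i(T).
\]
For the same reason, \eqref{eq:jump} gives
\[
\gap_j(\bX,k)\ge c_j(X_k)-c_j(X_j)\ge10n^2\eta\, c_j(T).
\]
We apply Theorem~\ref{thm:repair} to $(\bX,T)$ with this $\eta$, which is at most $1/(20n^2)$.
The resulting extension is EF after renumbering.
It shields the pair $(j,k)$, which was not shielded in $(\bB,R)$ because $j\to k$ is an arc.

Step~2 makes no query.
Since $\log(1/\eta)=O(n\log n)$, Steps~1 and~3 each take $O(n^5\log n)$ queries.
\end{proof}

\subsection{The Complete Protocol}

\paragraph{The Algorithm}
We keep a set $A$ of active agents whose bundles are EF among themselves (see Algorithm~\ref{alg:main}).
Gaps, shields and the graph $G$ now refer only to the active agents and their bundles.
If $G$ is strongly connected, we create a new shield.
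Otherwise, some nonempty proper subset of $A$ has no outgoing arc, and it alone continues to divide the residue.

\begin{algorithm}[htb]
\caption{Envy-Free Chore Division}\label{alg:main}
$A\gets N$, $R\gets[0,1]$, and $B_i\gets\emptyset$ for all $i\in N$\;
\While{$|A|\ge2$}{
 let $G$ be the exposure graph of $((B_i)_{i\in A},R)$\;
 \eIf{$G$ is strongly connected}{
  extend the state by Lemma~\ref{lem:shield}, and renumber the active bundles so that they are EF\;
 }{
  replace $A$ by a nonempty proper subset of $A$ that no arc of $G$ leaves\;
 }
}
add $R$ to the bundle of the only active agent\;
\KwOut{$(B_1,\ldots,B_n)$}
\end{algorithm}

\begin{proofof}{Theorem~\ref{thm:main}}
There are at most $n^2$ unshielded pairs at the start, and each use of Lemma~\ref{lem:shield} lowers their number.
Shrinking $A$ does not raise it, because every remaining agent keeps her own bundle as a favorite and so her gaps are unchanged.
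The lemma is therefore used at most $n^2$ times, and $A$ shrinks at most $n-1$ times.
The algorithm stops after $O(n^7\log n)$ queries with a complete allocation $\bB^*$.

We show by backward induction that $\bB^*$ is EF within every set that was active at some time.
This is trivial for the last set, which is a singleton.
Suppose that $A$ is replaced by $A'$ when the state is $(\bB,R)$, and that $\bB^*$ is EF within $A'$.
Each $j\in A\setminus A'$ ends with $B_j$.
The final bundles of $A'$ are, in some order, the bundles $B_i$ for $i\in A'$, enlarged by parts of $R$.
\begin{itemize}
\item An agent $j\in A\setminus A'$ envied no bundle of $A$ in $\bB$.
Her own bundle is unchanged and the others have not shrunk, so she envies nobody in $A$.
\item An agent $i\in A'$ does not envy the final bundle that grew from $B_i$.
Since no arc leaves $A'$, every $j\in A\setminus A'$ satisfies
\[
c_i(B^*_i)\le c_i(B_i)+c_i(R)\le c_i(B_j)=c_i(B^*_j).
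\]
\end{itemize}
Thus $\bB^*$ is EF within $A$.
The first active set is $N$, which completes the proof.
\end{proofof}

The proof works from any EF state whose bundles and residue cover $[0,1]$.
This lets us make the allocation nearly even as well.

\begin{corollary}\label{cor:perfect}
For every $\epsilon\in(0,1)$, a complete EF allocation with $|c_i(B_k)-1/n|\le\epsilon$ for all $i,k\in N$ can be found deterministically with $O(n^7\log n+n^4\log(1/\epsilon))$ queries.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:repair} to empty bundles, with $R=[0,1]$ and $\eta=\epsilon/(20n^2)$.
Renumber the bundles and run Algorithm~\ref{alg:main} from the resulting state.
By~(iii), every final bundle costs every agent at least $1/n-9n\eta$.
The $n$ costs sum to $1$, so each is also at most $1/n+9n^2\eta$.
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclusion}

We have shown that a chore can be divided without envy by a deterministic protocol with $O(n^7\log n)$ queries.
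We leave three questions open.
The first is the true exponent, since the known lower bounds are only quadratic.
The second is whether the running time can also be made polynomial; the only step that takes exponential time is the enumeration in Algorithm~\ref{alg:quantile}.
The third concerns unequal obligations.
For positive integer weights with sum $D$, cloning the agents in Theorem~\ref{thm:main} gives a weighted envy-free allocation with $O(D^7\log D)$ queries.
It would be interesting to know whether a bound polynomial in $n$ and $\log D$ is possible, as it is for proportional cake cutting~\cite{CF20}.

\end{document}
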